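# The automorphism group of $U_q(\mathfrak{sl}_n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all algebra automorphisms of the Drinfeld–Jimbo algebra $U_q(\mathfrak{sl}_n)$, for every $n\ge3$ and transcendental $q$. Modulo explicit rescalings of the generators, the automorphism group is the direct product of the braid group modulo its centre with a group of order two.

## 1. Introduction

Launois and Lenagan [LL] conjectured that the automorphisms of $n\times n$ quantum matrices are generated by a torus and the transposition, and proved this for $n=3$. Yakimov proved their conjecture [Y1] and the Andruskiewitsch–Dumas conjecture on $U_q^+(\mathfrak g)$ [Y2]. Goodearl and Yakimov [GY] extended the method to other quantum nilpotent algebras. These algebras are connected graded, and the key step is to exclude unipotent automorphisms.

That method does not apply to the quantum group $U_q(\mathfrak g)$ itself, which has Lusztig's braid automorphisms, of unbounded degree. The best previous results are the following.

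* Alev and Chamarie [AC] computed $\operatorname{Aut}U_q(\mathfrak{sl}_2)$.
* The Hopf algebra automorphisms are known (see [CM]).
* Wang [W] recently determined the groups induced by $\operatorname{Aut}U_q(\mathfrak g)$ on the Cartan subalgebra and on the centre, leaving the full group open.

To our knowledge the full group was not known for any simple $\mathfrak g$ of rank at least two. We determine it in type $A$.

Let $\Bbbk$ be a field of characteristic zero, let $q\in\Bbbk$ be transcendental over $\mathbb Q$, and let $n\ge3$. Let $U=U_q(\mathfrak{sl}_n)$, with generators $E_i,F_i$ ($1\le i<n$) and $K_\lambda$ ($\lambda$ in the root lattice $Q$), as in [J]. The braid group $B_n$ acts on $U$ by Lusztig's automorphisms $T_b$. The Chevalley involution $\omega$ exchanges $E_i$ with $F_i$ and inverts $K_\lambda$. Let $D$ be the group of automorphisms
$$K_\lambda\mapsto\chi(\lambda)K_\lambda,\qquad E_i\mapsto\chi(\alpha_i)c_iE_iK_{\gamma(\alpha_i)},\qquad F_i\mapsto c_i^{-1}K_{-\gamma(\alpha_i)}F_i,$$
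where $\chi\in\operatorname{Hom}(Q,\{\pm1\})$, $c_i\in\Bbbk^\times$, and $\gamma\in\operatorname{End}(Q)$ is self-adjoint. Its subgroup $\{\chi=1\}$ is $(\Bbbk^\times)^{n-1}\times\mathbb Z^{n(n-1)/2}$.

**Theorem A.** *Every $\Bbbk$-algebra automorphism of $U$ has the form $d\,T_b$ or $d\,T_b\,\omega$, with $d\in D$ and $b\in B_n$. The subgroup $D$ is normal, and*
$$\operatorname{Aut}(U)/D\;\cong\;\bigl(B_n/Z(B_n)\bigr)\times\mathbb Z/2 .$$

For $n=3$ the quotient is $PSL_2(\mathbb Z)\times\mathbb Z/2$. We do not treat other Cartan types or algebraic values of $q$.

The proof has three steps.

1. Specializing at a root of unity gives a Poisson automorphism of a finite cover of the dual Poisson–Lie group (§2, §5).
2. Every such automorphism descends to the dual group and, after rescaling, preserves a real form consisting of Hermitian matrices (§3).
3. It then preserves signatures. Signature $(1,n-1)$ leads to complex hyperbolic space, where a length reduction produces the braid (§4).

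Passing to a Poisson centre is a known device; see [T]. Step 2 uses the multiplicative Gelfand–Tsetlin system; compare [AM, KW]. Step 3 is modelled on Artin's characterization of braids among automorphisms of a free group [A]. Valuations were used to study automorphisms of $SL_2$-character varieties in [MS].

Throughout, $x\sim y$ means that $x$ and $y$ differ by a unit factor.

## 2. The dual group

Let $H$ be the variety of pairs $(b^+,b^-)\in SL_n(\mathbb C)^2$ with $b^+$ upper triangular, $b^-$ lower triangular, $b^+_{jj}=t_j$ and $b^-_{jj}=t_j^{-1}$. Put $a_{ij}=b^+_{ij}$ for $i<j$ and $a_{ij}=b^-_{ij}$ for $i>j$, and set
$$e_i=a_{i,i+1},\qquad f_i=a_{i+1,i},\qquad \kappa_i=t_i/t_{i+1}.$$
The ring $\mathcal O=\mathbb C[H]$ is a polynomial ring in the $a_{ij}$ over the coordinate ring of the diagonal torus. We write $\deg$ for the total degree in the $a_{ij}$. We grade $\mathcal O$ by *weight*, giving $a_{ij}$ the weight of the $(i,j)$ matrix unit.

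The standard Poisson bracket of the dual group $H$ is, for $B\in\{b^+,b^-\}$,
$$\{B_{ij},b^\pm_{kl}\}=(\operatorname{sgn}(k-i)\mp1)\,B_{kj}b^\pm_{il}+(\operatorname{sgn}(l-j)\pm1)\,B_{il}b^\pm_{kj}.\tag{1}$$
In particular the $t_j$ commute, and
$$\{t_j,a_{kl}\}=(\delta_{jk}-\delta_{jl})t_ja_{kl},\qquad \{e_i,f_i\}=2(\kappa_i^{-1}-\kappa_i),\qquad \{a_{ij},e_j\}=2t_ja_{i,j+1}\quad(i<j).\tag{2}$$
Place $1,\dots,n$ in order on a circle. For distinct $i,j,k,l$, (1) gives
$$\{a_{ij},a_{kl}\}=\begin{cases}\pm2a_{il}a_{kj}&\text{if the chords $ij$ and $kl$ cross,}\\0&\text{otherwise.}\end{cases}\tag{3}$$

Let $\tau$ be the conjugate-linear involution of $\mathcal O$ with $\tau(b^\pm_{ij})=b^\mp_{ji}$. It preserves the bracket. By (2) and its image under $\tau$, the $e_i,f_i,t_j^{\pm1}$ generate $\mathcal O$ as a Poisson algebra.

Let $b^\pm_{[m]}$ be the upper left $m\times m$ blocks, and put
$$\Delta_m(z)=\det\bigl(zb^-_{[m]}-b^+_{[m]}\bigr).$$
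The coefficients of $\Delta_n$ generate a polynomial ring $Z$ of Casimir functions. The ring $\mathcal O$ is faithfully flat over $Z$. Indeed, $(b^+,b^-)\mapsto(b^-)^{-1}b^+$ is étale, the characteristic polynomial map of $SL_n$ is flat, and diagonal pairs give surjectivity. Hence elements of $Z$ without a common factor have no common factor in $\mathcal O$.

The *mutation* $\sigma_i\in\operatorname{Aut}(H)$ performs the following column and row operations on both $b^+$ and $b^-$:
$$(\mathrm{col}_i,\mathrm{col}_{i+1})\mapsto(\mathrm{col}_{i+1}-t_i^{-1}e_i\,\mathrm{col}_i,\ \mathrm{col}_i),$$
$$(\mathrm{row}_i,\mathrm{row}_{i+1})\mapsto(\mathrm{row}_{i+1}-t_if_i\,\mathrm{row}_i,\ \mathrm{row}_i).$$
It exchanges $t_i$ and $t_{i+1}$, permutes weights accordingly, preserves $\Delta_n$, and commutes with $\tau$.

Let $\check U\supset U$ be obtained by adjoining $K_\lambda$ for all weights $\lambda$. Let $\check U_\varepsilon$ be its De Concini–Kac specialization at a primitive $\ell$-th root of unity $\varepsilon\in\mathbb C$, with $\ell>n$ prime. Its centre has the Poisson bracket given by first-order terms of commutators. We use three results of De Concini, Kac and Procesi [DKP]; see also [DP].

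**(F1)** The $\ell$-th powers of the root vectors and of the $K_\lambda$ generate a central Poisson subalgebra. After rescaling the bracket, it is isomorphic to $\mathcal O$. The $K_\lambda^\ell$ are the monomials in the $t_j$, and $E_i^\ell\sim e_i$, $F_i^\ell\sim f_i$. Each $a_{ij}$ is a unit times a weight vector of $U_\varepsilon^+$ (if $i<j$) or of $U_\varepsilon^-$ (if $i>j$), of height $\ell|i-j|$.

**(F2)** The centre of $\check U_\varepsilon$ is $\mathcal O\otimes_Z\widetilde Z$. Here $\widetilde Z$ is a polynomial ring, finite and free over $Z$. It is generated by the specializations of the central elements of $\check U$ attached to the fundamental representations.

**(F3)** Each $T_i$ preserves $\mathcal O$. After replacing all $T_i$ by their inverses if necessary, $T_i$ acts on $H$ as $\sigma_i$ followed by conjugation by a diagonal matrix whose entries are units of $\mathcal O$ [DKP, §7.5]. See also [B], and [MR, §2] for Lusztig's action in matrix generators.

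By (F3), words $w$ in the $\sigma_i^{\pm1}$ correspond to braid words $b$ of the same length, with
$$T_b(a_{ij})\sim a_{ij}\circ w\qquad(i\ne j).\tag{4}$$

The next two sections prove the following Poisson form of Theorem A.

**Theorem B.** *Let $\widetilde Z\supseteq Z$ be a polynomial ring, finite and free over $Z$. Extend the bracket $\widetilde Z$-linearly to $\widetilde{\mathcal O}=\mathcal O\otimes_Z\widetilde Z$. Let $\psi$ be a Poisson automorphism of $\widetilde{\mathcal O}$ fixing $\widetilde Z$ pointwise and fixing each $t_j$. Then $\psi(\mathcal O)=\mathcal O$, and there is a pure braid $b$ with*
$$\psi T_b(e_i)\sim e_i,\qquad \psi T_b(f_i)\sim f_i\qquad(1\le i<n).$$
*The length of $b$ is bounded in terms of $n$ and $\max_i\deg\psi(e_i)$ only.*

## 3. Poisson automorphisms are real

Let $\mathcal K=\operatorname{Frac}\mathcal O$. The bracket extends uniquely to an algebraic closure $\overline{\mathcal K}$. For $x\neq0$ put $\delta_x=x^{-1}\{x,\cdot\}$. This is a derivation of both the product and the bracket, and
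$$\delta_{xy}=\delta_x+\delta_y,\qquad \delta_xy/y=-\delta_yx/x .$$

### 3.1. The Gelfand–Tsetlin grading

Let $\Omega\subset\overline{\mathcal K}$ be the algebraic closure of $\operatorname{Frac}Z$. For $m<n$ let $\xi_{m,1},\dots,\xi_{m,m}$ be the roots of $\Delta_m$. They are distinct, as one sees at diagonal points, and their product is $(t_1\cdots t_m)^2$.

Let $\Lambda$ be the multiplicative group generated by these roots and the $t_j$. Let $L$ be the field generated by $\mathcal K$, $\Omega$ and $\Lambda$. Put $N=n(n-1)/2$ and $W=S_1\times\dots\times S_{n-1}$. For $\nu\in\operatorname{Hom}(\Lambda,\mathbb Q)$ set
$$L_\nu=\{f\in L:\ \delta_\xi f=\nu(\xi)f\text{ for all }\xi\in\Lambda\}.$$
Then $\bigoplus_\nu L_\nu$ is a graded Poisson algebra.

**Lemma 1.**

1. *$\Lambda$ is free abelian of rank $N$. A basis of $\Lambda$ and the $a_{ij}$ with $i<j$ are algebraically independent generators of $L$ over $\Omega$. The extension $\mathcal K/\operatorname{Frac}Z$ is purely transcendental.*
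2. *$W$ acts on $L$, permuting the roots and fixing $\mathcal K\Omega$. The group $\operatorname{Gal}(\Omega/\operatorname{Frac}Z)$ acts on $L$, fixing $\mathcal K$ and $\Lambda$. The map $\tau$ extends to an automorphism of $L$ that preserves $\Omega$ and inverts every element of $\Lambda$. All these maps preserve the bracket, and $\tau(L_\nu)=L_{-\nu}$.*
3. *$\mathcal O\subset\bigoplus_\nu L_\nu$ and $L_0=\Omega(\Lambda)$. The $\nu$ with $L_\nu\ne0$ span $\operatorname{Hom}(\Lambda,\mathbb Q)$.*

*Proof.* Fix $m<n$. Let $M(z)=zb^-_{[m]}-b^+_{[m]}$, with adjugate $M^\sharp(z)$. Let $\mathbf c$ be the column $(a_{k,m+1})_{k\le m}$ and $\mathbf r$ the row $(a_{m+1,k})_{k\le m}$. The matrices
$$\Pi_a=b^-_{[m]}M^\sharp(\xi_{m,a})/\Delta_m'(\xi_{m,a})$$
are the spectral projectors of $b^+_{[m]}(b^-_{[m]})^{-1}$. The entries of $\mathbf c$ are independent of the $m\times m$ blocks, so the vectors $\Pi_a\mathbf c$ are nonzero and form a basis. We have
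$$\Delta_{m+1}(z)=(zt_{m+1}^{-1}-t_{m+1})\Delta_m(z)+z\,\mathbf rM^\sharp(z)\mathbf c ,$$
and the linear map $\mathbf r\mapsto\mathbf rM^\sharp(z)\mathbf c$ is injective. So $\mathbf r$ is a rational function of the $m\times m$ blocks, $\mathbf c$, $t_{m+1}$ and the coefficients of $\Delta_{m+1}$.

By induction, $\mathcal K$ is generated by $t_1,\dots,t_{n-1}$, the $N$ non-extreme coefficients of $\Delta_2,\dots,\Delta_n$, and the $N$ elements $a_{ij}$ with $i<j$. These are $n^2-1=\dim H$ generators, so they are algebraically independent. This gives part 1 and the two group actions.

Applying $\tau$ to the coefficients of $\Delta_m(z)$ gives $(-z)^m\Delta_m(1/z)$. So any extension of $\tau$ to $\overline{\mathcal K}$ preserves $\Omega$ and $L$, and it inverts $\Lambda$ after composition with an element of $W$. The bracket is preserved by uniqueness of its extension. This proves part 2.

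Formula (1) is linear in $B$, so it applies to $B=zb^--b^+$. Multiply it by $M^\sharp(z)_{ji}$ and sum over $i,j\le m$. We find that $\Delta_m(z)$ commutes with the entries of $b^\pm_{[m]}$, and that
$$\{\Delta_m(z),\mathbf c\}=-\Delta_m(z)\mathbf c-2b^+_{[m]}M^\sharp(z)\mathbf c .$$
Thus $\{\Lambda,\Lambda\}=0$, and the derivations $D_{m,a}=\delta_{\xi_{m,a}}$ commute. Moreover $D_{m,a}$ kills the $m\times m$ blocks, and
$$D_{m,a}\mathbf c=2\Pi_a\mathbf c.\tag{5}$$
By (2) and (3), $D_{m,a}$ also kills $e_j$ for $j>m$. Hence $D_{m,a}(D_{m,a}-2)e_j=0$ for all $m,a,j$, and so $e_j\in\bigoplus L_\nu$. Applying $\tau$ and using Poisson generation gives $\mathcal O\subset\bigoplus L_\nu$.

Let $L^{(m)}=\Omega(\Lambda)(a_{ij}:i<j\le m)$. This field contains the $m\times m$ blocks, and each $D_{m,a}$ kills it. Write $\mathbf c$ in an eigenbasis defined over $L^{(m)}$. By (5), its coordinates satisfy $D_{m,a}z_b=2\delta_{ab}z_b$, and $L^{(m+1)}=L^{(m)}(z_1,\dots,z_m)$. So the joint kernel of $D_{m,1},\dots,D_{m,m}$ on $L^{(m+1)}$ is $L^{(m)}$.

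Descending induction gives $L_0=\Omega(\Lambda)$. The same triangular description shows that the $N$ derivations $D_{m,a}$ are linearly independent. Since $\bigoplus L_\nu$ generates the field $L$, the last assertion follows. ∎

### 3.2. Semisimple elements

Let $\mathcal A=\mathcal O\Omega\cong\mathcal O\otimes_Z\Omega$. For $f\in\mathcal A$ write $f=\sum f_\nu$ with $f_\nu\in L_\nu$, and let $P(f)$ be the convex hull of $\{\nu:f_\nu\ne0\}$. This polytope is $W$-stable.

Call $x\in\mathcal A$ *semisimple* if it is a weight vector of nonzero weight and $\delta_x$ is diagonalizable on $\mathcal A[x^{-1}]$ with integer eigenvalues.

**Lemma 2.** *The elements $e_i$ and $f_i$ are semisimple. The derivation $\delta_{e_i}$ kills $e_if_i-\kappa_i-\kappa_i^{-1}$, and $\delta_{e_i}\kappa_i=-2\kappa_i$.*

*Proof.* Put $\delta=\delta_{e_i}$. The two formulas follow from (2). They show that $f_i$ is a sum of eigenvectors with integer eigenvalues. Such sums form a Poisson subalgebra, so it suffices to check the other generators.

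The $t_j$ are eigenvectors, $\delta f_{i\pm1}=\mp f_{i\pm1}$, and $\delta$ kills $e_j,f_j$ for $|i-j|>1$. Put $u_+=t_{i+1}a_{i,i+2}/e_i$ and $u_-=t_ia_{i-1,i+1}/e_i$. Then $\delta e_{i\pm1}=\delta u_\pm=\pm2u_\pm$, so $e_{i\pm1}$ is a sum of two eigenvectors. For $f_i$, apply $\tau$. ∎

We will use the following observation. Let $x,f\in\mathcal A$, and let $p$ be a polynomial with constant coefficients. Suppose that a linear functional attains its maximum on $P(x)$ only at $\mu$, and attains its maximum on $P(f)$ at $\mu'$. Then
$$p(\delta_x)f=0\quad\Longrightarrow\quad p(\delta_{x_\mu})f_{\mu'}=0.\tag{6}$$
Indeed, with $k=\deg p$, the hypothesis reads $\sum_jp_jx^{k-j}\{x,\cdot\}^jf=0$. Take the component of degree $k\mu+\mu'$.

A *degree function* $v$ is the negative of a valuation. We write $f\approx g$ if $v(f-g)<v(f)$, and $o(1)$ for an element of negative degree.

**Lemma 3.** *Let $x$ be semisimple, $\mu$ a vertex of $P(x)$, and $\eta=\pm1$. There is a degree function $v=v^\eta_{x,\mu}$ on $L$, trivial on $\Omega$, with the following properties.*

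* **(a)** *For $0\neq f\in\mathcal A$, $v(f)$ is the largest eigenvalue of $\eta\delta_x$ occurring in $f$.*
* **(b)** *$v(\sum f_\nu)=\max v(f_\nu)$. On $\Omega[\Lambda]$ we have $v(\sum c_\xi\xi)=\max\{-\eta\mu(\xi):c_\xi\neq0\}$.*
* **(c)** *$x\approx x_\mu$.*
* **(d)** *For $f\in L^\times$, both $\delta_xf/f$ and $\delta_{x_\mu}f/f$ have the form $\eta v(f)+o(1)$.*

*Proof.* We first construct $v$ for some $\mu$, and then show that every vertex occurs.

The eigenspace grading gives $\operatorname{Frac}\mathcal A=k_0(u)$, where $\delta_xk_0=0$ and $\eta\delta_xu=du$ with $d>0$. The bracket is homogeneous in $u$. Embed the algebraic extension $L$ in the field of Puiseux series in $u^{-1}$ over $\overline{k_0}$. Both $\delta_x$ and the bracket extend termwise to this field. By uniqueness, they restrict to the given ones on $L$.

Let $v$ be $d$ times the degree in $u$. Then (a) and the first half of (d) hold, and
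$$v(\delta_gf)\le v(f)\qquad(f,g\in L^\times).\tag{7}$$

Each component of a finite sum of joint eigenvectors is obtained by applying a polynomial in the operators. So (7), applied to the $\delta_\xi$, gives $v(\sum f_\nu)=\max v(f_\nu)$. For $0\ne z\in L_\nu$ we have $\delta_z\xi=-\nu(\xi)\xi$. By Lemma 1(3), these operators separate the elements of $\Lambda$. So in the same way $v(\sum c_\xi\xi)=\max\{v(\xi):c_\xi\ne0\}$.

For $\xi\in\Lambda$, the relation $-\delta_\xi x/x=\eta v(\xi)+o(1)$ says that
$$v\Bigl(\sum_\nu\bigl(\nu(\xi)+\eta v(\xi)\bigr)x_\nu\Bigr)<v(x).$$
Hence exactly one component $x_\mu$ has degree $v(x)$, and $v(\xi)=-\eta\mu(\xi)$. This proves (b) and (c) for this $\mu$. The rest of (d) follows from (7), since with $g=x/x_\mu=1+o(1)$ we have $\delta_gf/f=-\delta_f(g-1)/g=o(1)$.

Now let $\nu$ be any vertex of $P(x)$. For $I\subset\{1,\dots,m\}$ put $\xi_I=\prod_{a\in I}\xi_{m,a}$. Apply (6) to $f=\sum_{|I|=j}\xi_I\in\mathcal O\cap L_0$ and the minimal polynomial of $\delta_x$ on $f$. Each $-\nu(\xi_I)$ is a root of this polynomial, so
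$$-\eta\nu(\xi_I)\le v(f)=\max_{|I'|=j}\bigl(-\eta\mu(\xi_{I'})\bigr).$$
For $j=m$ equality holds, because $x$ is a weight vector. These are the inequalities defining a product of permutohedra, so $\nu\in\operatorname{conv}(W\mu)$. Thus $P(x)=\operatorname{conv}(W\mu)$, and its vertices form the orbit $W\mu$. Composing $v$ with elements of $W$ gives every vertex. ∎

**Lemma 4.** *Let $x,x'$ be semisimple with $P(x)=P(x')$, and let $\mu$ be a vertex. Then $x'_\mu=c\,\xi\,x_\mu$ for some $c\in\Omega^\times$ and $\xi\in\Lambda$. If $\xi=1$, then $x'=cx$.*

*Proof.* Put $r=x'_\mu/x_\mu\in L_0$. The derivations $\delta_{x_\mu}$ and $\delta_{x'_\mu}$ have the same restriction $\partial$ to $L_0$. By (6) with $f=x'$, the element $r$ is a sum of eigenvectors of $\partial$ with integer eigenvalues. By symmetry, so is $r^{-1}$. Units of a $\mathbb Z$-graded domain are homogeneous, so $r$ is an eigenvector of $\partial$.

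Let $0\ne z\in L_\nu$ and put
$$g=\delta_{x'_\mu}z/z-\delta_{x_\mu}z/z=-\delta_zr/r .$$
Both terms of the difference lie in $L_0$, where $v^+_{x,\mu}$ and $v^+_{x',\mu}$ agree by (b). So (d) gives $g=g_0+o(1)$ with $g_0\in\mathbb Q$. Since $\delta_z$ commutes with $\partial$ on $L_0$, we have $\partial g=0$. By (d), a nonzero element killed by $\partial$ has degree zero. Hence $g=g_0$.

So $r$ is an eigenvector of all the $\delta_z$. By Lemma 1(3), these span the Lie algebra of the torus $\operatorname{Spec}\Omega[\Lambda]$. Therefore $r=c\xi$.

If $\xi=1$, then $\delta_{x_\mu}=\delta_{x'_\mu}$. By (d), $v^\eta_{x,\mu}=v^\eta_{x',\mu}$ for both signs. By (a), both functions vanish at $x'$, and so $\delta_xx'=0$. Now $x'/x-c$ is killed by $\delta_x$ and has negative degree by (c). By (d) it is zero. ∎

### 3.3. Descent and reality

**Proposition 5.** *Let $\psi$ be as in Theorem B. Then $\psi(\mathcal O)=\mathcal O$. After composing $\psi$ with conjugation by a constant diagonal matrix, $\psi\tau=\tau\psi$ on $\mathcal O$.*

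*Proof.* Embed $\widetilde Z$ in $\Omega$. Then $\widetilde{\mathcal O}\subset\mathcal A$, and $\psi$ extends $\Omega$-linearly to $\mathcal A$. It preserves weights by (2). Fix $i$, and put $x=\psi(e_i)$, $y=\psi(f_i)$ and $\kappa=\kappa_i$. Both $x$ and $y$ are semisimple.

*Descent.* Let $g\in\operatorname{Gal}(\Omega/\operatorname{Frac}Z)$. Then $gx$ is semisimple and $P(gx)=P(x)$. By Lemma 4, $g(x_\mu)=c\xi x_\mu$ at a vertex $\mu$. Some positive power of $g$ fixes $x$, so a positive power of $\xi$ lies in $\Omega$. Hence $\xi=1$ and $gx\in\Omega x$.

Write $x=\sum x^{(s)}\zeta_s$, where $x^{(s)}\in\mathcal O$ and $(\zeta_s)$ is a $Z$-basis of $\widetilde Z$. Each $x^{(s)}$ is an $\Omega$-linear combination of the conjugates $gx$, so it lies in $\Omega x$. The $x^{(s)}$ are therefore proportional over $\mathcal K\cap\Omega=\operatorname{Frac}Z$.

Write $x^{(s)}=z_sx_0$, with $x_0\in\mathcal K$ and with the $z_s\in Z$ having no common factor. They have no common factor in the factorial ring $\mathcal O$ either, so $x_0\in\mathcal O$. Thus $x=\zeta x_0$ with $\zeta\in\widetilde Z$.

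Applying $\psi^{-1}$ shows that $\zeta$ divides $e_i$ in $\widetilde{\mathcal O}$. The norm of $\zeta$ to $Z$ then divides a power of $e_i$ in $\mathcal O$. Having weight zero, it is a unit of $\mathcal O$, hence of $Z$. So $\zeta$ is a constant and $x\in\mathcal O$. The same holds for $y$ and for $\psi^{-1}$. Poisson generation gives $\psi(\mathcal O)=\mathcal O$.

*Reality.* Let $\mu$ be a vertex of $P(x)$, and use $v^+_{x,\mu}$. Lemma 2 and (a) give $xy\approx\kappa^{-1}$. By (c), $y\approx\kappa^{-1}/x_\mu\in L_{-\mu}$. By (b), $y_{-\mu}\neq0$ and
$$x_\mu y_{-\mu}\approx\kappa^{-1}.\tag{8}$$
In particular $-P(x)\subset P(y)$.

The same reasoning applies to $\tau\psi\tau$, which sends $e_i,f_i$ to $x'=\tau y$ and $y'=\tau x$. Since $P(x')=-P(y)$ and $P(y')=-P(x)$, it gives the reverse inclusion. So $P(x')=P(x)$, and also
$$x'_\mu y'_{-\mu}\approx\kappa^{-1}.\tag{9}$$
By (b), the relations (8) and (9) refer to the same degree function on $L_0$.

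By Lemma 4, $x'_\mu=c\xi x_\mu$. Applying $\tau$ gives $y_{-\mu}=\tau(c)\xi^{-1}y'_{-\mu}$. Hence
$$x'_\mu y'_{-\mu}=c\,\tau(c)^{-1}\xi^2\,x_\mu y_{-\mu}.$$
By (8) and (9), $c\,\tau(c)^{-1}\xi^2\approx1$, which forces $\xi=1$ by (b). Lemma 4 now gives $\tau y=cx$, with $c\in\mathcal K\cap\Omega=\operatorname{Frac}Z$.

In lowest terms, the numerator of $c$ divides $\tau y$ and its denominator divides $x$. Both $\tau y$ and $x$ are irreducible of nonzero weight, so $c\in\mathbb C^\times$.

Let $J$ be the ideal generated by the $a_{kl}$. Modulo $J^2$ we have $x\equiv ue_i$ and $y\equiv u'f_i$, where $u,u'$ are functions on the diagonal torus. Reducing $\{x,y\}=\{e_i,f_i\}$ modulo $J$ gives $uu'=1$. Also $\tau u'=cu$. Evaluating at the identity gives $c=|u(1)|^{-2}>0$.

A constant diagonal conjugation replaces $(x,y)$ by $(\sqrt c\,x,\,y/\sqrt c)$, simultaneously for all $i$. Then $\tau y=x$. So $\psi$ commutes with $\tau$ on Poisson generators, hence on $\mathcal O$. ∎

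## 4. Hyperbolic geometry and braids

Write $\mathbf i=\sqrt{-1}$. A point of $H$ is *real* if $b^-$ is the conjugate transpose of $b^+$. Then $|t_j|=1$, and
$$h=(b^+-b^-)/2\mathbf i$$
is Hermitian with diagonal entries $\operatorname{Im}t_j$. Call a real point *admissible* if all $\operatorname{Im}t_j>0$.

Normalize $\psi$ as in Proposition 5, and let $\Psi$ be the corresponding automorphism of $H$. It preserves real points, the $t_j$, and $\det h$. It fixes diagonal points, because $\psi$ preserves weights.

**Lemma 6.** *At admissible points with $\det h\ne0$, the map $\Psi$ preserves the signature of $h$.*

*Proof.* Write $h=h_0+A$, with $h_0$ its positive diagonal part. Let $k$ be the number of negative eigenvalues of $h$. Diagonalizing $h_0^{-1/2}Ah_0^{-1/2}$ shows that $\det(h_0+sA)$ has exactly $k$ zeros in $[0,1]$, counted with multiplicity.

The image of this path under $\Psi$ is a polynomial path $h'(s)$ of Hermitian matrices with the same determinant, and $h'(0)=h_0$. At each zero, the number of negative eigenvalues changes by at most the corank, which is at most the multiplicity of the zero. So $h'(1)$ has at most $k$ negative eigenvalues. The same argument for $\Psi^{-1}$ gives equality. ∎

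### 4.1. A tree metric

Consider a path of admissible points, polynomial in $s\in\mathbb R$, with constant $t_j$. Assume that $h(s)$ has signature $(1,n-1)$ for $s\gg0$. Regard $h$ as a Hermitian form on $\mathbb C[s]^n$, linear in the second variable.

Call $p\in\mathbb C[s]^n$ a *point* if $h(p,p)$ is a positive constant, and put
$$d(p,p')=\deg_s h(p,p').$$
For large $s$, the positive lines of $h(s)$ form complex hyperbolic space, with
$$\cosh\operatorname{dist}(p,p')=\frac{|h(p,p')|}{\sqrt{h(p,p)\,h(p',p')}}.$$
Thus $\operatorname{dist}(p,p')=d(p,p')\log s+O(1)$. Complex hyperbolic space is Gromov hyperbolic [BH, II.10 and III.H]. Dividing by $\log s$, we see that $d$ is a pseudometric, and that the products $(p|p')_o=\frac12\bigl(d(o,p)+d(o,p')-d(p,p')\bigr)$ satisfy
$$(p|p'')_o\ge\min\{(p|p')_o,\ (p'|p'')_o\}.$$
So $(p|p')_o>0$ is an equivalence relation on the points at positive distance from $o$. We call its classes *directions* at $o$. Induction on $k$ gives:

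**(G)** Let $y_0,\dots,y_k$ be points with consecutive distances positive. If $y_{j-1}$ and $y_{j+1}$ lie in different directions at $y_j$ for $0<j<k$, then $d(y_0,y_k)=\sum_j d(y_j,y_{j+1})$.

A *frame* is a basis $(p_1,\dots,p_n)$ of points, with labels $t_j$ such that $|t_j|=1$ and $h(p_j,p_j)=\operatorname{Im}t_j$. It determines a path of real points by $b^+_{jj}=t_j$ and $b^+_{ij}=2\mathbf i\,h(p_i,p_j)$ for $i<j$. The standard basis gives the original path. The complex reflections
$$r_j(p)=p-2\mathbf i\,t_j^{-1}h(p_j,p)\,p_j$$
preserve $h$, and $r_jp_j=t_j^{-2}p_j$. We need three facts, which follow directly from the definitions.

* The mutation $\sigma_i$ replaces $(p_i,p_{i+1})$ by $(r_ip_{i+1},p_i)$.
* Applying $\sigma_1,\dots,\sigma_{n-1}$ in turn gives $(r_1p_2,\dots,r_1p_n,p_1)$. Up to the isometry $r_1$ and a scalar on the last vector, this is the *rotation* $(p_2,\dots,p_n,p_1)$.
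* In the basis $(p_j)$, the matrix of $g=r_1\cdots r_n$ is $(b^+)^{-1}b^-$. Indeed, $r_j$ changes only the $j$-th coordinate, and the formula for that change is the $j$-th row of $b^+(gp)=b^-p$.

**Lemma 7.** *Suppose that along the path the coefficients of $\Delta_n$ have degree at most $n$ in $s$. Suppose also that after any sequence of mutations all the $a_{ij}$ are nonconstant. Then some sequence of mutations achieves $\deg_s a_{j,j+1}=1$ for all $j\in\mathbb Z/n$. Its length is bounded in terms of $n$ and the initial $\max_i\deg_se_i$.*

*Proof.* The *perimeter* of a frame is the integer $\rho=\sum_{j\in\mathbb Z/n}d(p_j,p_{j+1})$. Rotation preserves it. By hypothesis, $d(p_i,p_j)\ge1$ for $i\ne j$ in every frame that we reach.

Suppose that for some $j$ the points $p_{j-1}$ and $r_jp_{j+1}$ lie in the same direction at $p_j$. After rotating, assume $j=1$. Thus
$$d(p_n,r_1p_2)<d(p_n,p_1)+d(p_1,p_2).\tag{10}$$
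The polynomial $h(p_n,r_1p_2)-h(p_n,p_2)$ has degree equal to the right side of (10). Hence so does $h(p_n,p_2)$, and $p_n,p_2$ lie in different directions at $p_1$. So there is $c$ with $2\le c<n$ such that $p_c$ and $p_{c+1}$ lie in different directions at $p_1$.

Applying $\sigma_1,\dots,\sigma_{c-1}$ gives the frame
$$(r_1p_2,\dots,r_1p_c,\ p_1,\ p_{c+1},\dots,p_n).$$
We have $d(r_1p_c,p_1)+d(p_1,p_{c+1})=d(p_c,p_{c+1})$. With (10), this shows that the perimeter has strictly decreased.

Initially $\rho\le2(n-1)\max_i\deg_se_i$, by the triangle inequality. So after boundedly many mutations, $p_{j-1}$ and $r_jp_{j+1}$ lie in different directions at $p_j$ for every $j$.

Extend the indices periodically and put $y_j=r_1\cdots r_{j-1}p_j$. Up to an isometry and scalars, $(y_{j-1},y_j,y_{j+1})$ is $(p_{j-1},p_j,r_jp_{j+1})$. So (G) gives
$$d(p_1,g^mp_1)=m\rho\qquad(m\ge1).$$
Up to order and sign, the coefficients of the characteristic polynomial of $g$ are those of $\Delta_n$. By Cayley–Hamilton, the entries of $g^m$ have degree at most $mn+O(1)$. Hence $\rho\le n$, and each of its $n$ terms equals $1$. ∎

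### 4.2. Proof of Theorem B

Choose $t_1,\dots,t_n$ on the unit circle, near $e^{2\pi\mathbf i/n}$, with product $1$. Since $n\ge3$, we have $\operatorname{Im}t_j>0$. Choose a Hermitian matrix $A$ with zero diagonal and all other entries near $1$. It has signature $(1,n-1)$. Consider the ray of admissible points
$$h(s)=\operatorname{diag}(\operatorname{Im}t_j)+sA.\tag{11}$$

For each mutation word $w$ and each $i\neq j$, the function $a_{ij}\circ w\circ\Psi$ is nonzero and has nonzero weight. So it has positive degree. There are countably many of these functions, and nonempty open sets of real points are Zariski dense in $H$. By Baire's theorem we can choose $(t,A)$ so that each of them has degree in $s$ along the ray equal to its degree in $\mathcal O$.

By Lemma 6, the image of the ray under $\Psi$ has signature $(1,n-1)$ for $s\gg0$. It has the same $\Delta_n$ as the ray, with coefficients of degree at most $n$ in $s$. So Lemma 7 applies to it.

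By (4), we obtain a braid $b$ of bounded length such that the Poisson automorphism $\theta=\psi T_b$ satisfies $\deg\theta(a_{j,j+1})=1$ for all $j\in\mathbb Z/n$. Write $\theta(t_j)=t_{\pi(j)}$. Weights and irreducibility give
$$\theta(a_{j,j+1})\sim a_{\pi(j),\pi(j+1)}.$$
Since $\psi$ and the mutations commute with $\tau$, also $\theta(a_{j+1,j})\sim a_{\pi(j+1),\pi(j)}$.

By (3), the functions attached to disjoint sides of the $n$-gon commute. So the bracket of the two corresponding functions $a_{\pi(j),\pi(j+1)}$ is a scalar multiple of their product. By (3) again, no two chords of the cycle $\pi(1),\dots,\pi(n)$ cross. A noncrossing cycle through all vertices of a convex polygon is its boundary. Hence $\pi$ is dihedral.

After further rotations, $\pi$ is either the identity or the longest permutation $w_0$. In the second case, compose with $T_{w_0}$, which satisfies $T_{w_0}(E_i)\sim F_{n-i}$ and $T_{w_0}(F_i)\sim E_{n-i}$. We obtain $\psi T_b(e_i)\sim e_i$ and $\psi T_b(f_i)\sim f_i$, with $b$ pure and of bounded length. The normalization of $\psi$ affects these relations only by constants. ∎

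### 4.3. Braids that act by units

**Lemma 8.** *If $T_b(a_{ij})\sim a_{ij}$ for all $i\ne j$, then $b$ is central in $B_n$.*

*Proof.* Use the ray (11), with no $t_j$ a root of unity. Its standard frame has $d(p_i,p_j)=1$ for $i\neq j$. Let the free group on $r_1,\dots,r_n$ act through the reflections. For $i,j\ne l$ and $m\ne0$, the polynomial
$$h(p_i,r_l^mp_j)=h(p_i,p_j)+\frac{t_l^{-2m}-1}{\operatorname{Im}t_l}\,h(p_i,p_l)\,h(p_l,p_j)$$
has degree $2$. So $p_i$ and $r_l^mp_j$ lie in different directions at $p_l$.

Let $u$ be a reduced word with $k\ge1$ syllables, not beginning with a power of $r_i$ and not ending with a power of $r_j$. By (G), $d(p_i,up_j)=k+1$. Hence for $i\ne j$ and arbitrary $u$, the equality $d(p_i,up_j)=1$ forces $u\in\langle r_i\rangle\langle r_j\rangle$.

The braid $b$ is pure. Its mutation word sends the frame to $(u_jp_j)$, where $r_j\mapsto u_jr_ju_j^{-1}$ is the associated Artin automorphism. By hypothesis, all pairwise distances are still $1$. So $u_i^{-1}u_j\in\langle r_i\rangle\langle r_j\rangle$.

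We may multiply each $u_j$ on the right by a power of $r_j$, and so assume $u_1=u_2=u$. For $j\ge3$ we then have
$$u^{-1}u_j\in\langle r_1\rangle\langle r_j\rangle\cap\langle r_2\rangle\langle r_j\rangle=\langle r_j\rangle .$$
Thus the Artin automorphism is conjugation by $u$. It fixes $r_1\cdots r_n$, so $u$ is a power of this element. By faithfulness of Artin's action [A], $b$ is a power of the full twist. ∎

## 5. Proof of Theorem A

Filter $\check U$ and $\check U_\varepsilon$ by giving $E_i,F_i$ degree $1$ and $K_\lambda$ degree $0$. Write $|\cdot|$ for the filtration degree. The PBW basis is adapted to this filtration, and the associated graded algebras are domains [DP]. Hence $|\cdot|$ is additive on products, and the units of $U$ are the elements $cK_\lambda$ with $c\in\Bbbk^\times$.

Let $U^0$ be the span of the $K_\lambda$, and let $\varphi\in\operatorname{Aut}(U)$.

**Step 1: reduction to automorphisms fixing $U^0$.** This step is contained in [W]; we include the short argument for type $A$.

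We have $\varphi(K_\lambda)=\chi(\lambda)K_{w\lambda}$ with $w\in GL(Q)$. Every one-dimensional representation sends $K_{\alpha_i}$ to $\pm1$. Composing $\varphi$ with the counit therefore shows that $\chi$ takes values in $\{\pm1\}$. After composing with an element of $D$, assume $\chi=1$.

The twist of the vector representation by $\varphi$ is then a simple $n$-dimensional module of type 1. So it is the vector representation or its dual, and $w\in\pm S_n$. After composing with a braid automorphism, and with $\omega$ if necessary, we may assume that $\varphi$ fixes $U^0$ pointwise.

Now $\varphi$ preserves weights, so it extends to $\check U$, fixing all $K_\lambda$. It preserves the left ideal $\sum\check UE_i$, which contains every element whose weight is a simple root. So it commutes with the Harish-Chandra projection. That projection is injective on the centre, so $\varphi$ fixes the centre of $\check U$ pointwise.

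**Step 2: specialization.** Put $d_0=\max_i|\varphi(E_i)|$. Let $\mathcal B$ be a finite set of pure braids that suffices in Theorem B whenever $\max_i\deg\psi(e_i)\le d_0$. It does not depend on $\ell$.

Choose a finitely generated $\mathbb Q$-subalgebra $R\subset\Bbbk$ containing:

* $q^{\pm1}$ and $(q^2-q^{-2})^{-1}$;
* the PBW coefficients of $\varphi^{\pm1}(E_i)$, of $\varphi^{\pm1}(F_i)$, and of the central elements in (F2);
* the nonzero PBW coefficients of $\varphi T_b(E_i)$ and $\varphi T_b(F_i)$ for $b\in\mathcal B$, and their inverses.

Since $q$ is transcendental, $\operatorname{Spec}R$ dominates the $q$-line. After localizing, $R$ is smooth over $\mathbb Q[q]$. For a large prime $\ell$, there is therefore a homomorphism $R\to\mathbb C$ sending $q$ to a primitive $\ell$-th root of unity $\varepsilon$. By smoothness it lifts to $R\to\mathbb C[[\hbar]]$ with $q\mapsto\varepsilon e^\hbar$.

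Thus $\varphi$ specializes to an automorphism $\varphi_\varepsilon$ of $\check U_\varepsilon$ that lifts over $\mathbb C[[\hbar]]$. Its restriction $\psi$ to the centre is therefore Poisson. It fixes the $t_j$ and $\widetilde Z$. By (F1) and (F2), Theorem B applies.

We have $\psi(e_i)\in\mathcal O$ and $|\psi(e_i)|=|\varphi_\varepsilon(E_i)^\ell|\le\ell d_0$. By (F1) and the triangular decomposition, $|f|\ge\ell\deg f$ for $f\in\mathcal O$. So $\deg\psi(e_i)\le d_0$. Hence there is $b\in\mathcal B$ with
$$\bigl(\varphi_\varepsilon T_b(E_i)\bigr)^\ell\sim E_i^\ell,\qquad \bigl(\varphi_\varepsilon T_b(F_i)\bigr)^\ell\sim F_i^\ell .$$
It follows that $\varphi_\varepsilon T_b(E_i)$ and $\varphi_\varepsilon T_b(F_i)$ have filtration degree $1$. No nonzero PBW coefficient of these elements vanished under specialization. So $\theta=\varphi T_b$ satisfies $|\theta(E_i)|=|\theta(F_i)|=1$.

**Step 3: $\theta$ lies in $D$.** The automorphism $\theta$ fixes $U^0$. By weight and degree, $\theta(E_i)=E_iu_i$ and $\theta(F_i)=u_i'F_i$ with $u_i,u_i'\in U^0$. The Harish-Chandra projection of $[\theta E_i,\theta F_i]=[E_i,F_i]$ gives $u_iu'_i=1$. So $u_i=c_iK_{\gamma_i}$.

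For $i\ne j$, the relation $[\theta E_i,\theta F_j]=0$ gives $(\gamma_i,\alpha_j)=(\gamma_j,\alpha_i)$. Hence $\theta\in D$. This proves that $D$, the $T_b$ and $\omega$ generate $\operatorname{Aut}(U)$.

**Step 4: the quotient.** Steps 1 and 3 also show that $D$ consists exactly of the automorphisms that multiply each $E_i$ and $F_i$ by a unit. Since $\gamma$ is self-adjoint, an element of $D$ multiplies every weight vector of $U^+$ or $U^-$ by a unit. Each of $T_i^{\pm1}$ and $\omega$ sends every $E_j$ and $F_j$ to a unit times such a vector. Hence they normalize $D$.

The defining formulas for $T_i$ show that $\omega T_i$ and $T_i\omega$ agree on the $E_j,F_j$ up to scalars. So $\omega$ commutes with the $T_i$ modulo $D$, and we obtain a surjection
$$B_n\times\mathbb Z/2\longrightarrow\operatorname{Aut}(U)/D .$$

An element of the kernel acts trivially on $Q$. Since $-1\notin S_n$ for $n\ge3$, it lies in $B_n$. If $T_b\in D$, then specialization and (F1) give $T_b(a_{ij})\sim a_{ij}$ for all $i\neq j$. So $b$ is central by Lemma 8.

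Conversely, $Z(B_n)$ is generated by the full twist, which acts as $T_{w_0}^2$. This multiplies each $E_i$ and $F_i$ by a unit, so it lies in $D$. The kernel is therefore exactly $Z(B_n)$. ∎
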